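# The $C^1$ stability conjecture for non-invertible maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^1$ self-map of a closed manifold is structurally stable if and only if it is a local diffeomorphism satisfying Axiom A and the strong transversality condition for several pasts. Sufficiency was known on surfaces and conjectured in higher dimensions. We also prove that every local diffeomorphism is a uniform limit of structurally stable maps.

## 1. Introduction

Let $M\subset\mathbb R^q$ be a closed connected smooth manifold of dimension $m\ge1$, and put $d_0(f,g)=\max_x|f(x)-g(x)|$. A map $f\in C^1(M,M)$ is *structurally stable* if, for every $g$ that is $C^1$-close to $f$, there is a homeomorphism $h$ of $M$ with $h\circ f=g\circ h$.

Let $f$ be a local diffeomorphism, hence a finite covering. It satisfies *Axiom A* if its nonwandering set $\Omega$ is hyperbolic and is the closure of the set of periodic points. A *past* of $x$ is a sequence $p=(x_{-n})_{n\ge0}$ with $x_0=x$ and $f(x_{-n-1})=x_{-n}$. Put

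$$E^s(x)=\{v\in T_xM: |Df^n_xv|\to0\},\qquad E^u(p)=\{v\in T_xM:|(Df^n_{x_{-n}})^{-1}v|\to0\}.$$

Under Axiom A these are the tangent spaces to the stable and unstable manifolds. The *strong transversality condition* is the following.

> **(T)** For every $x\in M$ and all distinct pasts $p_1,\dots,p_k$ of $x$, the spaces $E^s(x),E^u(p_1),\dots,E^u(p_k)$ are in general position. That is, if $\alpha_i\in T_x^*M$ annihilates $E^u(p_i)$ for each $i$ and $\sum\alpha_i$ annihilates $E^s(x)$, then all the $\alpha_i$ vanish.

### Previous results

For diffeomorphisms, structural stability is equivalent to Axiom A and (T), by Robbin [Rb], Robinson [Rs] and Mañé [M2]. For non-invertible maps the following was known.

- Expanding maps are stable (Shub [Sh1]). Other non-invertible Anosov endomorphisms are not (Mañé–Pugh [MP], Przytycki [P1]).
- A stable map is a local diffeomorphism satisfying Axiom A and (T). This is due to Przytycki [P2], Aoki–Moriyasu–Sumi [AMS] and Iglesias–Portela–Rovella [IPR2]; see §5.
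- The converse holds when there are no basic sets of saddle type ([IPR1]; see also [B2]), and it holds on oriented surfaces [IPR2]. The surface theorem answered a question of Przytycki from 1977.
- Berger and Kocsard [BK] proved stability of the inverse limit in every dimension, under a weaker transversality condition. That conjugacy need not descend to $M$.

The converse in all dimensions is stated as a conjecture in [IPR2, §1]. Berger states it as a generalization of Przytycki's conjecture in [B3, after Definition 3.14].

### New results

**Theorem A.** *For $f\in C^1(M,M)$ the following are equivalent.*

- **(a)** *$f$ is structurally stable.*
- **(b)** *$f$ is a local diffeomorphism satisfying Axiom A and* (T).
- **(c)** *$f$ is a local diffeomorphism, and every continuous section of $f^*TM$ equals $v\circ f-Df\,v$ for some continuous vector field $v$.*
- **(d)** *There is $K$ such that every $g$ that is $C^1$-close to $f$ is conjugate to $f$ by a homeomorphism $h$ with $d_0(h,\mathrm{id})\le K\,d_0(f,g)$.*

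The implication (b)⇒(a) proves the conjecture. We quote (a)⇒(b) and prove everything else. For earlier work deriving Axiom A from versions of (c) and (d), see [I].

**Theorem B.** *For every $C^1$ local diffeomorphism $f$ of $M$ and every $\kappa>0$, there is a smooth structurally stable map $F$, homotopic to $f$ through local diffeomorphisms, with $d_0(f,F)<\kappa$.*

For diffeomorphisms this is the theorem of Smale [Sm2] and Shub [Sh2]. It follows that $M$ carries a non-invertible stable map exactly when it has a smooth self-covering with more than one sheet.

### Method

Our proof has some resemblance to that of Berger's persistence theorem for normally expanded stratifications [B1]. There the perturbed object is a fixed point of a *pull-back* operator, which contracts the expanded normal directions. The construction is organized along a filtration, and injectivity is proved at the end by following pairs of points with the same image. Theorem B uses a fact that also appears as an example in [B1]: the stable manifolds of a stable diffeomorphism form a normally expanded stratification.

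We do not apply Berger's theorem itself. Like the surface proof in [IPR2], it needs compatible invariant foliations near the strata. We replace these by one inequality for covectors (§2), and solve the linearized pull-back equation on finite trees of preimages (§3).

The passage to covectors goes back to Mañé [M1], and our injectivity argument is a variant of Robbin's [Rb]. For invertible maps, Tikhomirov [T] solves cohomological equations by gluing and averaging finite-time solutions, a device related to §3.1.

## 2. Two linear conditions

In §§2–4, $f$ is a $C^1$ local diffeomorphism and $\beta\ge1$ bounds $\|(Df_x)^{-1}\|$. For $\alpha\in T^*_xM$ put
$$f_\#\alpha=\alpha\circ(Df_x)^{-1}\in T^*_{fx}M.$$

Let $\mathcal E$ be the space of finitely supported functions $\xi$ on $M\times\mathbb Z$ with $\xi(x,t)\in T_x^*M$. We call $t$ the time. Put
$$\|\xi\|=\sum_{x,t}|\xi(x,t)|,\qquad (P\xi)(y,t)=\sum_{fx=y}f_\#\xi(x,t-1).$$
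Then $\|P\|\le\beta$. The first condition is:

> **(U)** There is $C$ such that $\|\xi\|\le C\|\xi-P\xi\|$ for all $\xi\in\mathcal E$.

**Lemma 2.1.** *Let $1\le k\le k'$. If $\|P^k\xi\|\le\frac14(\|\xi\|+\|P^{k'}\xi\|)$, then $\|\xi\|\le3k'\beta^{k'}\|\xi-P\xi\|$.*

*Proof.* Put $e=k'\beta^{k'}\|\xi-P\xi\|$. Telescoping gives $\|P^i\xi-\xi\|\le e$ for $i\le k'$. Hence $\|\xi\|-e\le\frac12\|\xi\|+\frac14e$. ∎

For $y\in M$ and $R\ge1$, consider the tree
$$\mathcal T_R(y)=\{(z,j):0\le j\le R,\ f^jz=y\}$$
and the equation
$$v(z,j)-(Df_z)^{-1}v(fz,j-1)=\eta(z,j)\qquad(1\le j\le R),\tag{1}$$
where $v(z,j),\eta(z,j)\in T_zM$. Vector-valued functions always carry the sup norm. The second condition is:

> **(S)** There is $C$ such that, for every $R$ and all $y$ in a dense set (which may depend on $R$), equation (1) has for every $\eta$ a solution with $\|v\|\le C\|\eta\|$.

**Lemma 2.2.** *Each of* (U) *and* (c) *implies* (S).

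*Proof.* Place the vertex $(z,j)$ at time $-j$. The adjoint of the finite-dimensional operator in (1) is then $I-P$, restricted to fields supported on the vertices with $j\ge1$. The dual norms are the norm of $\mathcal E$. So (U) implies (S) by duality.

Now assume (c). The operator $Lv=v-(Df)^{-1}(v\circ f)$ is then onto on continuous vector fields. By the open mapping theorem, $Lv=\eta$ has a solution with $\|v\|\le C\|\eta\|$.

If $y$ is not fixed by any of $f,\dots,f^R$, then $(z,j)\mapsto z$ is injective on $\mathcal T_R(y)$. Data on the tree extend to a continuous vector field of the same norm, and so (1) is solvable with the required bound.

Such points $y$ are dense. Otherwise, let $n$ be the least integer for which $\mathrm{Fix}(f^n)$ has interior. This interior contains a point $z$ of least period $n$, and $Df^n_z=I$. Then $\sum_{j<n}(Df_z^j)^{-1}Lv(f^jz)=0$ for every $v$, contradicting surjectivity. ∎

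## 3. Condition (S) implies (c) and (d)

Assume (S), and put $C_1=(m+1)C+1$. Let $\Pi_x:\mathbb R^q\to T_xM$ be the orthogonal projection, and set
$$B(x)=(Df_x)^{-1}\Pi_{fx}:\mathbb R^q\to\mathbb R^q.$$

### 3.1. An approximate right inverse

An *extension* is a set $X$ with maps $f_X:X\to X$ and $\mathrm{pr}:X\to M$ such that $\mathrm{pr}\circ f_X=f\circ\mathrm{pr}$, and such that $\mathrm{pr}$ maps $f_X^{-1}(w)$ bijectively onto $f^{-1}(\mathrm{pr}\,w)$ for every $w$. The basic example is $X=M$; a second appears in §3.3. On bounded functions $u:X\to\mathbb R^q$ define
$$L_Xu(w)=u(w)-B(\mathrm{pr}\,w)\,u(f_Xw).$$
We construct linear operators $J_X$, given by the same formula for all extensions, such that
$$\|J_X\|\le C_1,\qquad\|I-L_XJ_X\|\le\tfrac14.\tag{2}$$

**Linear solvers on trees.** Let $y$ be as in (S). A solution of (1) with $\eta=0$ is determined by its value at the root $(y,0)$, so the kernel has dimension $m$. By Auerbach's lemma there is a projection $Q$ onto this kernel with $\|Q\|\le m$.

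The map $\eta\mapsto(I-Q)v$, where $v$ is any solution of (1), is well defined and linear, with norm at most $(m+1)C$. For $\mathbb R^q$-valued data, apply this map to the tangential part and add the normal part of the data. This gives a linear operator $\eta\mapsto v$ of norm at most $C_1$ that solves
$$v(z,j)-B(z)v(fz,j-1)=\eta(z,j)\qquad(1\le j\le R).$$

**Gluing.** Fix $R\ge16\beta C_1$. Cover $M$ by finitely many small open balls $O_i$. Let $\Gamma_i$ be the finite set of inverse branches $\gamma:O_i\to M$ of the maps $f^j$, $0\le j\le R$, each labelled by its $j$. Take the balls so small that every $B\circ\gamma$ has oscillation at most $1/(8C_1)$.

Evaluation identifies $\Gamma_i$ with $\mathcal T_R(y)$ for each $y\in O_i$. Choose one point of $O_i$ as in (S), and let $S_i$ be its solver, viewed as an operator on functions on $\Gamma_i$. Let $(\chi_i)$ be a smooth partition of unity with $\operatorname{supp}\chi_i\subset O_i$.

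For $w\in X$, the map $\mathrm{pr}$ identifies the tree $\mathcal T_R(w)$ of $f_X$-preimages of $w$ with $\mathcal T_R(\mathrm{pr}\,w)$. Given a bounded $\eta:X\to\mathbb R^q$, define functions on this tree by
$$\eta_w(z,j)=\eta(z),\qquad v_w=\sum_i\chi_i(\mathrm{pr}\,w)\,S_i\eta_w .$$
Then $\|v_w\|\le C_1\|\eta\|$. By the choice of the balls,
$$|v_w(z,j)-B(\mathrm{pr}\,z)v_w(f_Xz,j-1)-\eta(z)|\le\tfrac18\|\eta\|\qquad(1\le j\le R).\tag{3}$$

**Averaging.** Write $w_j=f_X^jw$ and define
$$J_X\eta(w)=\frac1R\sum_{j=1}^Rv_{w_j}(w,j).\tag{4}$$
Clearly $\|J_X\|\le C_1$. With $B=B(\mathrm{pr}\,w)$, a shift of the index gives
$$L_XJ_X\eta(w)=\frac1R\sum_{j=1}^R\big[v_{w_j}(w,j)-Bv_{w_j}(w_1,j-1)\big]+\frac BR\big[v_{w_1}(w_1,0)-v_{w_{R+1}}(w_1,R)\big].$$
By (3), the first term is within $\frac18\|\eta\|$ of $\eta(w)$. The second has norm at most $2\beta C_1\|\eta\|/R\le\frac18\|\eta\|$. This proves (2).

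Write $L=L_M$ and $J=J_M$. Both preserve $C^0(M,\mathbb R^q)$. By (2), $LJ$ is invertible on this space, so $L$ is onto. Since $Lu$ and $u$ have the same normal part, $L$ is also onto on continuous vector fields. This proves (c).

### 3.2. The pull-back equation

Put $\varepsilon=1/(4C_1)$, and let $\pi$ be the nearest-point retraction of a tubular neighbourhood onto $M$. By the inverse function theorem and compactness, there are $\rho,r>0$ and a $C^1$-neighbourhood $\mathcal U$ of $f$ such that the following hold for all $g\in\mathcal U$ and $x\in M$.

- The map $g$ is injective on the $2\rho$-ball of $M$ about $x$.
- For $y\in\mathbb R^q$ with $|y-fx|\le r$, the point $\pi(y)$ has a $g$-preimage $\psi_g(x,y)$ within distance $\rho$ of $x$. It depends continuously on $(x,y)$.
- For any two such points $y,y'$,
$$|\psi_g(x,y)-\psi_g(x,y')-B(x)(y-y')|\le\varepsilon|y-y'|.\tag{5}$$

Inequality (5) holds because $D_y\psi_g(x,y)\to B(x)$, uniformly in $x$, as $g\to f$ in $C^1$ and $y\to fx$.

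Shrink $\mathcal U$ so that $4\beta C_1d_0(f,g)\le r$. For continuous $u:M\to\mathbb R^q$ with $\|u\|\le r$, define the pull-back
$$G(u)(x)=\psi_g\big(x,\,fx+u(fx)\big)-x.$$
Since $\psi_g(x,gx)=x$, inequality (5) gives $\|G(0)\|\le2\beta d_0(f,g)$.

On the ball $\|\eta\|\le r/C_1$ of $C^0(M,\mathbb R^q)$, consider
$$\Theta(\eta)=\eta-J\eta+G(J\eta).$$
By (2) and (5), its Lipschitz constant is at most $\|I-LJ\|+\varepsilon C_1\le\frac12$. Also $\|\Theta(0)\|\le r/(2C_1)$. So $\Theta$ has a fixed point $\eta$, and
$$\|\eta\|\le4\beta\,d_0(f,g).\tag{6}$$

Put $u=J\eta$ and $h(x)=x+u(x)$. Then $u=G(u)$, which says that $h(x)=\psi_g(x,h(fx))$. Hence $h$ takes values in $M$, and
$$g\circ h=h\circ f,\qquad d_0(h,\mathrm{id})\le4\beta C_1\,d_0(f,g).$$

### 3.3. The map $h$ is injective

Let
$$Z=\{(x,x')\in M^2:h(x)=h(x')\},\qquad\Delta=\max_Z|x-x'|\le2\|u\|.$$
We show that $\Delta=0$ when $d_0(f,g)$ is small. All constants below are independent of $g$. We may assume that $\|u\|<\rho$ and $\Delta<\min(\rho,r)$.

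*The set $Z$ is an extension*, with $f_Z=f\times f$ and $\mathrm{pr}(x,x')=x$. It is invariant because $hf=gh$. Let $(y,y')\in Z$ and $fz=y$, and put $z'=\psi_f(z,y')$. The points $h(z)$ and $h(z')$ lie within $2\rho$ of $z$ and have the same image under $g$. Thus $(z,z')\in Z$. Local injectivity of $f$ shows that this is the only preimage of $(y,y')$ in $Z$ with first coordinate $z$.

For a function $a$ on $M$, define $\delta a(x,x')=a(x)-a(x')$ on $Z$. We claim that
$$\delta u=J_Z(\delta\eta)+e,\qquad\|e\|\le K_1\|\eta\|\Delta,\tag{7}$$
where $K_1=C_1\sum_i\operatorname{Lip}\chi_i$.

To see this, take $(x,x')\in Z$ and $1\le j\le R$, and put $(y,y')=(f^jx,f^jx')$. Suppose that $\chi_i(y)\neq0$ or $\chi_i(y')\ne0$. If $\Delta$ is small, both points lie in $O_i$, and $|\gamma y-\gamma y'|<\rho$ for all $\gamma\in\Gamma_i$. By induction on depth and local injectivity, the vertices of the tree above $(y,y')$ in $Z$ are the pairs $(\gamma y,\gamma y')$. In particular, a single branch $\gamma_0$ of depth $j$ sends $y$ to $x$ and $y'$ to $x'$.

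The $(i,j)$ terms of (4) for $J\eta(x)$, $J\eta(x')$ and $J_Z\delta\eta(x,x')$ are therefore
$$\chi_i(y)\,S_i\eta_y(\gamma_0),\qquad\chi_i(y')\,S_i\eta_{y'}(\gamma_0),\qquad\chi_i(y)\,S_i(\eta_y-\eta_{y'})(\gamma_0).$$
The first minus the other two equals $(\chi_i(y)-\chi_i(y'))\,S_i\eta_{y'}(\gamma_0)$. Since $|y-y'|\le\Delta$, summing over $i$ and averaging over $j$ gives (7).

On $Z$ we have $\delta u(x,x')=x'-x$, so $\|\delta u\|=\Delta$. Inequality (5) for the map $f$ gives
$$|L_Z\delta u(x,x')|=|x-x'-B(x)(fx-fx')|\le\varepsilon\Delta.$$
Apply $L_Z$ to (7) and use (2):
$$\tfrac34\|\delta\eta\|\le\|L_ZJ_Z\delta\eta\|\le\varepsilon\Delta+(1+\beta)\|e\|.$$
Using (7) once more,
$$\Delta\le C_1\|\delta\eta\|+\|e\|\le\big(\tfrac13+K_2\|\eta\|\big)\Delta$$
for a constant $K_2$. By (6), this forces $\Delta=0$ when $d_0(f,g)$ is small.

So $h$ is injective. By invariance of domain its image is open. The image is also closed, so $h$ is a homeomorphism of $M$. This proves (d). ∎

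## 4. Axiom A and (T) imply (U)

Assume (b). Write $\Omega=\Omega_0\sqcup\Omega_+$, where $E^s=0$ on $\Omega_0$ and $E^s\ne0$ on $\Omega_+$. These sets are compact, and $f$ maps each onto itself. We use the following standard consequences of hyperbolicity (see [P1, P2]).

- If the forward orbit of $x$ converges to $\Omega_0$, then $E^s(x)=0$.
- If a past $p$ of $x$ converges to $\Omega_+$, then $E^u(p)\ne T_xM$.
- Each $y\in\Omega$ has a past $p$ in $\Omega$, and $E^s(y)\oplus E^u(p)=T_yM$.

Together with (T), they give two facts.

**(T1)** No full orbit converges to $\Omega_+$ in the past and to $\Omega_0$ in the future.

**(T2)** A point $y\in\Omega$ has at most one past converging to $\Omega_+$.

For (T2), let $p$ be a past of $y$ in $\Omega$. The annihilators of $E^s(y)$ and $E^u(p)$ already span $T^*_yM$, so (T) forces $E^u(p')=T_yM$ for every other past $p'$.

### 4.1. A filtration with bounded branching

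**Proposition 4.1.** *There are a set $W\subset M$ with $f(W)\subset W$, and constants $c$, $b$ and $\lambda\in(0,1)$, such that for all $n\ge0$:*

1. *if $f^nx\notin W$, then $\|(Df^n_x)^{-1}\|\le c\lambda^n$;*
2. *every $y\in M$ has at most $b$ preimages under $f^n$ in $W$.*

*Proof.* For each neighbourhood $V$ of $\Omega$ there is a number $\tau(V)$ such that every orbit has at most $\tau(V)$ terms outside $V$. Indeed, $M\setminus\operatorname{int}V$ is covered by finitely many wandering open sets, and an orbit visits each of them at most once.

Choose disjoint compact neighbourhoods $V_0,V_+$ of $\Omega_0,\Omega_+$ with $f(V_0)\cap V_+=f(V_+)\cap V_0=\emptyset$. Take $V_0$ so small that $\|(Df_x^n)^{-1}\|\le c_0\lambda^n$ whenever $x,\dots,f^{n-1}x\in V_0$, for some $c_0\geq1$ and $\lambda\in(0,1)$.

Put $\tau=\tau(V_0\cup V_+)$. Every orbit consists of at most $\tau$ exceptional terms and at most $\tau+1$ *runs*, that is, maximal blocks of consecutive terms in $V_0$ or in $V_+$. In particular, every past and every forward orbit converges to $\Omega_0$ or to $\Omega_+$.

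*Step 1. There is $\ell_0$ such that no orbit has $\ell_0$ consecutive terms in $V_+$ and, at a later time, $\ell_0$ consecutive terms in $V_0$.*

Otherwise, take orbit segments that begin with a run in $V_+$ and end with a run in $V_0$, with both lengths tending to infinity. After passing to a subsequence, the pattern of runs and exceptional terms is constant, and each run has either constant length or length tending to infinity.

Among the runs of the second kind, some run in $V_+$ is followed next by a run in $V_0$. The gap between these two is bounded. Place time zero at the end of the first and pass to a limit. The resulting orbit contradicts (T1).

Now let $W_\ell$ be the set of points having a past with $\ell$ consecutive terms in $V_+$. Clearly $f(W_\ell)\subset W_\ell$.

*Step 2. If $x_\nu\in W_{\ell_\nu}$, $\ell_\nu\to\infty$ and $x_\nu\to x$, then $x$ has a past converging to $\Omega_+$.*

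Take pasts $p_\nu$ that witness $x_\nu\in W_{\ell_\nu}$. We may assume that they converge termwise to a past $p$ of $x$. Suppose that $p$ converges to $\Omega_0$. Then, for large $\nu$, the past $p_\nu$ has $\ell_0$ consecutive terms in $V_0$ at fixed positions. Its $\ell_\nu$ consecutive terms in $V_+$ must come earlier in time, contradicting Step 1.

*Step 3. There are $\ell$ and a neighbourhood $V$ of $\Omega$ such that each point of $V$ has at most one preimage in $W_\ell$.*

Otherwise there are points $y_\nu\to y\in\Omega$, each with two preimages in $W_{\ell_\nu}$, where $\ell_\nu\to\infty$. Distinct preimages of a point are uniformly separated. So, along a subsequence, they converge to two distinct preimages of $y$. By Step 2, this contradicts (T2).

Put $W=W_\ell$. If $f^nx\notin W$, the segment $x,\dots,f^nx$ has at most $\tau+(\tau+1)\ell$ terms outside $V_0$, and at most $\tau+1$ runs in $V_0$. This gives assertion 1.

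The iterated preimages of $y$ that lie in $W$ form a subtree, since $f(W)\subset W$. By Step 3, each path from the root of this subtree meets at most $\tau(V)$ vertices at which the subtree branches. If $f$ has $d$ sheets, each level therefore has at most $b=d^{\tau(V)}$ vertices. This gives assertion 2. ∎

### 4.2. Covectors on boundedly many orbits

Let $\mathcal E_b\subset\mathcal E$ be the set of fields supported on at most $b$ points, all at the same time. It is preserved by $P$.

**Lemma 4.2.** *There is $N\ge1$ such that $\|P^N\xi\|\le\frac12\max_{0\le j\le2N}\|P^j\xi\|$ for all $\xi\in\mathcal E_b$.*

*Proof.* Otherwise there are $\xi^N\in\mathcal E_b$ with $\|P^N\xi^N\|=1$ and $\|P^j\xi^N\|\le2$ for $0\le j\le2N$.

List the support of $\xi^N$ using labels $a=1,\dots,b$, allowing repetitions. For $|j|\le N$, let $x^{N,a}_j$ be the image of the $a$-th point under $f^{N+j}$. Let $\zeta_j^{N,a}$ be the value of $P^{N+j}\xi^N$ at this image.

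Along a diagonal subsequence we may assume the following for every $j\in\mathbb Z$. The points $x_j^{N,a}$ converge to $x_j^a$, the covectors $\zeta_j^{N,a}$ converge to $\zeta_j^a$, and the relation
$$a\sim_ja'\iff x_j^{N,a}=x_j^{N,a'}$$
is independent of $N$ for large $N$. Inequivalent labels may have the same limit point; we still treat them separately.

We have $|\zeta_j^a|\le2$, and some $\zeta_0^a$ is nonzero. Moreover, $\zeta^a_j$ is the sum of the $f_\#\zeta^{a'}_{j-1}$, with one $a'$ from each $\sim_{j-1}$-class contained in the $\sim_j$-class of $a$. The relations $\sim_j$ become coarser as $j$ increases. Hence there is $j_0\geq0$ such that they are constant for $j\le-j_0$ and constant for $j\ge j_0$.

Choose $a$ with $\zeta^a_{-j_0}\ne0$, and put $x=x^a_{j_0}$. Let $a_1=a,a_2,\dots,a_k$ represent the $\sim_{-j_0}$-classes contained in the $\sim_{j_0}$-class of $a$. Then each $p_i=(x^{a_i}_j)_{j\le j_0}$ is a past of $x$. These pasts are distinct: just before two labels merge, their points are distinct preimages of one point, and so they stay separated in the limit.

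Put $\alpha_i=f_\#^{2j_0}\zeta^{a_i}_{-j_0}\in T_x^*M$. For $j\le-j_0$, the backward iterates of $\alpha_i$ along $p_i$ are the covectors $\zeta_j^{a_i}$, so they are bounded. The pairing of vectors with covectors is invariant under iteration. Hence $\alpha_i$ annihilates $E^u(p_i)$.

Similarly, $\sum\alpha_i=\zeta^a_{j_0}$ has bounded forward iterates, so it annihilates $E^s(x)$. Since $\alpha_1\ne0$, this contradicts (T). ∎

### 4.3. Proof of (U)

Choose $n$ with $2^{-n}\beta^N\le\frac14$, and put $k=nN$ and $k'=2k-N$. For $\xi\in\mathcal E_b$, write $a_j=\|P^j\xi\|$ and $A=\max_{0\le j\le2k}a_j$. By Lemma 4.2,
$$a_j\le\tfrac12\max_{|i-j|\le N}a_i\qquad(j\ge N).$$
Applying this $n$ times gives $a_k\le2^{-n}A$. If $A>0$, the same inequality shows that the maximum is attained at some $j<N$ or $j>k'$. Hence $A\le\beta^N(a_0+a_{k'})$, and
$$\|P^k\xi\|\le\tfrac14\big(\|\xi\|+\|P^{k'}\xi\|\big).\tag{8}$$

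Next let $\xi\in\mathcal E$ be supported in $W\times\mathbb Z$. Split it according to the value of $(f^{k'}x,t)$. By Proposition 4.1, each piece lies in $\mathcal E_b$. For each $i\le k'$, the images of the pieces under $P^i$ have disjoint supports. Summing over the pieces shows that (8) holds for $\xi$. Lemma 2.1 then gives
$$\|\xi\|\le C_W\|\xi-P\xi\|,\qquad C_W=3k'\beta^{k'}.\tag{9}$$

Finally, write an arbitrary $\xi\in\mathcal E$ as $\xi'+\xi''$, with $\xi'$ supported outside $W\times\mathbb Z$ and $\xi''$ inside it. Let $\mathbf 1$ denote restriction to $(M\setminus W)\times\mathbb Z$. Since $f(W)\subset W$, we have
$$\mathbf 1(\xi-P\xi)=(I-\mathbf 1P)\xi',\qquad(\mathbf 1P)^j=\mathbf 1P^j\quad(j\ge1).$$
By Proposition 4.1, $\|\mathbf 1P^j\|\le c\lambda^j$. The geometric series gives
$$\|\xi'\|\le\Big(1+\frac c{1-\lambda}\Big)\|\xi-P\xi\|.$$
By (9),
$$\|\xi''\|\le C_W\big(\|\xi-P\xi\|+(1+\beta)\|\xi'\|\big).$$
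These two inequalities prove (U). ∎

## 5. Proof of Theorem A

We have proved (b)⇒(U)⇒(S), (S)⇔(c) and (S)⇒(d). The implication (d)⇒(a) is trivial.

For (a)⇒(b) we use the following published necessary conditions ([IPR2, §1 and Theorem 1], which builds on [P2] and [AMS]). If $f$ is structurally stable, then:

- **(N1)** $f$ is a local diffeomorphism satisfying Axiom A.
- **(N2)** $f$ is injective on each basic set that is not expanding.
- **(N3)** If the unstable set of a basic set $\Lambda$ meets another basic set, then $\Lambda$ is expanding.
- **(N4)** The conclusion of (T) holds for pasts converging to saddle basic sets, that is, those neither expanding nor attracting.

These conditions imply (T). A past converging to an expanding set has $E^u(p)=T_xM$ and can be ignored. By (N4), it remains to treat a point $x$ with a past $p$ converging to a non-expanding attractor $\Lambda$.

Such a past lies in $\Lambda$, so $x\in\Lambda$. By (N3), any past of $x$ converging to a non-expanding basic set converges to $\Lambda$. It therefore lies in $\Lambda$, and equals $p$ by (N2). Since $E^s(x)\oplus E^u(p)=T_xM$, condition (T) holds at $x$. ∎

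## 6. Proof of Theorem B

We compose $f$ with a gradient flow run for a long time, and verify (U) directly.

**Lemma 6.1.** *There are smooth Morse–Smale gradient flows on $M$ whose orbits all have diameter less than any prescribed positive number.*

*Proof.* Multiply the Riemannian metric by a large factor. All constants below are independent of this factor, so it suffices to bound the diameters of orbits in the rescaled metric.

Cover $M$ by the closed unit balls about a maximal $1$-separated set. Split them into a bounded number of families so that, within each family, the concentric balls of radius $2$ are disjoint. For a function $H$, let $\sigma_H$ be the sum of $|\nabla H|$ and the least singular value of $\nabla^2H$.

For each $a>0$ there is $a'>0$ with the following property. Any smooth $H$ with $\|H\|_{C^3}\le1$ can be changed inside a given ball of radius $2$, by at most $a$ in $C^3$, so that $\sigma_H\ge a'$ on the concentric unit ball. Indeed, work in normal coordinates and add a small linear function, chosen by Sard's theorem, times a cutoff. The constant $a'$ is uniform because the functions $H$ and the rescaled metrics range over $C^2$-precompact sets.

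Start from $H=0$ and treat the families in turn. At each stage choose $a$ so small that $\|H\|_{C^3}$ stays below $1$ and the earlier lower bounds are at most halved. We obtain $H$ with $\|H\|_{C^3}\le1$ and $\sigma_H\ge c>0$ everywhere.

By the inverse function theorem, there are uniform $\rho,c'>0$ such that the critical points of $H$ are $4\rho$-separated and $|\nabla H|\ge c'$ outside their $\rho$-balls. A gradient orbit has length at most $2/c'$ outside these balls. It therefore meets boundedly many of them and has bounded diameter.

The same argument applies to all nearby metrics. For a generic nearby metric, the gradient flow of $H$ is Morse–Smale [Sm1]. ∎

Fix such a flow, with orbits of diameter less than $\kappa/2$, and let $\varphi$ be its time-one map. Its stable manifolds partition $M$ into finitely many submanifolds, and so do its unstable manifolds. Let $N^s\subset T^*M$ be the union of the conormal bundles of the stable manifolds, and define $N^u$ likewise. By the Morse–Smale condition, $N^s\cap N^u$ is the zero section. For a covector $\alpha$, write $\alpha_j=\varphi^j_\#\alpha$.

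**Lemma 6.2.** *There are continuous functions $\nu^s,\nu^u:T^*M\to[0,\infty)$, positively homogeneous of degree one, with zero sets $N^s$ and $N^u$ and with the following property. For every $\epsilon>0$, all sufficiently large $n$, and all $\alpha\in T^*M$,*
$$\nu^s(\alpha)+\nu^u(\alpha_n)\le\epsilon\,(|\alpha|+|\alpha_n|).\tag{10}$$

*Proof.* As in §4.2, a covector with bounded forward orbit lies in $N^s$. Conversely, each stable manifold is normally expanded, so $\alpha_j\to0$ as $j\to+\infty$ for $\alpha\in N^s$. The symmetric statements hold for $N^u$.

There is a constant $K$ such that
$$|\alpha_j|\le K(|\alpha_0|+|\alpha_n|)\qquad(0\le j\le n).\tag{11}$$
Otherwise there are orbit segments of covectors with maximal norm $1$ whose two ends tend to $0$. The position of the maximum then moves infinitely far from both ends. In the limit we get a unit covector with bounded full orbit. It lies in $N^s\cap N^u$, which is impossible.

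Letting $n\to\infty$ in (11) shows that
$$N^s=\{\alpha:|\alpha_j|\le K|\alpha|\text{ for all }j\ge0\}.$$
So $N^s$ is closed, and likewise $N^u$ is closed. On the unit sphere bundle, define $\nu^s$ and $\nu^u$ as the distances to the unit covectors of $N^s$ and $N^u$. Extend them homogeneously.

Suppose that $n\to\infty$ and $|\alpha|+|\alpha_n|=1$, where $\alpha$ may vary with $n$. By (11), every limit of the covectors $\alpha$ has bounded forward orbit, and every limit of the $\alpha_n$ has bounded backward orbit. Hence $\nu^s(\alpha)+\nu^u(\alpha_n)\to0$, which proves (10). ∎

By the multijet transversality theorem [GG, Chapter II, §4], there is a smooth local diffeomorphism $g$, arbitrarily $C^1$-close to $f$, with the following property. For all unstable manifolds $U_1,\dots,U_k$ and every stable manifold $S$ of $\varphi$, the map
$$(x_1,\dots,x_k)\mapsto(gx_1,\dots,gx_k),\qquad x_i\in U_i\text{ pairwise distinct},$$
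is transverse to $\{(y,\dots,y):y\in S\}$.

In terms of covectors, this says the following. If covectors $\alpha(x)\in N^u$ are given at the points $x\in g^{-1}(y)$, and $\sum_x g_\#\alpha(x)\in N^s$, then they all vanish. By compactness and homogeneity there is therefore a constant $C$ such that, for every $y$ and *arbitrary* covectors $\alpha(x)$ on $g^{-1}(y)$,
$$\sum_x|\alpha(x)|\le C\Big[\sum_x\nu^u(\alpha(x))+\nu^s\Big(\sum_xg_\#\alpha(x)\Big)\Big].\tag{12}$$

Put $F=\varphi^n\circ g$. Let $P$ be the operator of §2 for $F$, and let $\beta_g$ bound $\|(Dg)^{-1}\|$. Given $\xi\in\mathcal E$, apply (12) to the values of $P\xi$ on each fibre of $g$, at each time, and sum.

Each value of $P\xi$ is the image under $\varphi^n_\#$ of a value of the push-forward of $\xi$ by $g$. Likewise, $\varphi^n_\#$ carries the push-forward of $P\xi$ by $g$ to $P^2\xi$. So (10) bounds both terms on the right of (12), and
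$$\|P\xi\|\le C\epsilon\Big[\big(\beta_g\|\xi\|+\|P\xi\|\big)+\big(\beta_g\|P\xi\|+\|P^2\xi\|\big)\Big].$$

The constants $C$ and $\beta_g$ do not depend on $n$. Taking $\epsilon$ small and then $n$ large, we get
$$\|P\xi\|\le\tfrac14\big(\|\xi\|+\|P^2\xi\|\big)\qquad\text{for all }\xi\in\mathcal E.$$
By Lemma 2.1, $F$ satisfies (U). By Lemma 2.2 and §3, it is structurally stable.

If $g$ is $C^1$-close enough to $f$, then $d_0(f,F)<\kappa$, and $f$ is homotopic to $g$ through local diffeomorphisms. The flow supplies such a homotopy from $g$ to $F$. ∎
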